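\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hck}{Hck}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\gys}{gys}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cInd}{c-Ind}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\ca}{\mathcal}
\newcommand{\mf}{\mathfrak}
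\newcommand{\bb}{\mathbb}
\newcommand{\f}{\mathbf{f}}
\newcommand{\Ql}{\ol{\bb Q}_\ell}
\newcommand{\Gm}{\bb G_{\mathrm m}}
\newcommand{\ad}{\mathrm{ad}}

\begin{document}
\title{Cuspidal sheaves on the moduli of $G$-bundles\\ have irreducible $L$-parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a quasi-split reductive group over a $p$-adic field. We prove the conjecture of Hamann--Hansen--Scholze and of Takaya that a $\Ql$-sheaf on $\Bun_G$ is killed by all proper geometric constant terms if and only if it is supported on irreducible $L$-parameters. There is no restriction on $p$ or on the type of $G$. We also characterize the supercuspidal representations with irreducible Fargues--Scholze parameter by their characters, and show that the category of sheaves on $\Bun_G$ is generated from Whittaker sheaves by Hecke operators and Eisenstein series.
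\end{abstract}
\tableofcontents

\section{Introduction}
Let $F$ be a finite extension of $\bb Q_p$ with residue field $\bb F_q$, let $G/F$ be a quasi-split connected reductive group, and let $\ell\neq p$. We write $\Bun_G$ for the stack of $G$-bundles on the Fargues--Fontaine curve. A parabolic $P$ with Levi factor $M$ gives a diagram
\[ \Bun_M \xleftarrow{\ \mf q\ } \Bun_P \xrightarrow{\ \mf p\ } \Bun_G \]
and functors $\Eis_P=\mf p_!\mf q^*$ and $\CT_P=\mf q_!\mf p^*$. Hamann and Imai \cite{HI} found the correct normalization of these functors by computing the dualizing complex of $\Bun_P$. The normalization is a twist by an invertible sheaf and does not affect the statements below.

A sheaf is \emph{cuspidal} if $\CT_P$ kills it for all $P\neq G$. Hamann, Hansen and Scholze showed that $D(\Bun_G,\Ql)$ is the direct sum of its cuspidal part and the part generated by Eisenstein series \cite[Theorem 1.3.2]{HHS}. The spectral action of \cite{FS} gives a second decomposition, since the irreducible parameters form an open and closed substack of the stack of $L$-parameters. The summand $D(\Bun_G,\Ql)^{\mathrm{irr}}$ consists of cuspidal sheaves. The converse was conjectured in \cite[\S1.3]{HHS} and in \cite{Tak}. It is our main result.

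\begin{thm}[\S\ref{ssec:main}]\label{thm:main}
We have $D(\Bun_G,\Ql)^{\mathrm{cusp}}=D(\Bun_G,\Ql)^{\mathrm{irr}}$.
\end{thm}

Many supercuspidal representations have a reducible semisimple parameter, for instance $\theta_{10}$ for $\mathrm{Sp}_4$. By the theorem, every such representation is generated by geometric Eisenstein series, although all its Jacquet modules vanish.

We deduce Theorem \ref{thm:main} from a statement about characters. Let $\varphi_\pi$ be the Fargues--Scholze parameter of $\pi$, and $\Theta_\pi$ its character. For $\gamma$ strongly regular elliptic, let $\st\Theta_\pi(\gamma)$ be the average of $\Theta_\pi$ over the conjugacy classes in the stable class of $\gamma$.

\begin{thm}[\S\ref{ssec:packets}]\label{thm:packets}
For an irreducible supercuspidal representation $\pi$ of $G(F)$, the following are equivalent.
\begin{enumerate}
\item The parameter $\varphi_\pi$ is irreducible.
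\item The extension by zero of $\pi$ to $\Bun_G$ is cuspidal.
\item All irreducible representations of $G(F)$ with parameter $\varphi_\pi$ are supercuspidal.
\item On the elliptic set, $\st\Theta_\pi$ is a linear combination of supercuspidal characters.
\end{enumerate}
In this case the combination in (4) involves a generic representation for every Whittaker datum.
\end{thm}

This is the characterization of supercuspidal $L$-packets expected in \cite[\S3.5]{DR}. The last assertion is the existence statement in Shahidi's conjecture \cite[Conjecture 9.4]{Sha} for these packets. It has the following consequence, whose first part is an analogue of the theorem of F\ae rgeman and Raskin \cite{FR} for complex curves. We write $\ca W_G$ for a Whittaker sheaf and $T_V$ for the Hecke operators.

\begin{cor}[\S\ref{ssec:main}]\label{cor:gen}
If $A\neq0$ is cuspidal, then $R\Hom(\ca W_G,T_VA)\neq0$ for some $V$. The category $D(\Bun_G,\Ql)$ is generated under colimits and shifts by the objects $\Eis_P(T_V\ca W_M)$, where $P$ runs over the standard parabolics, including $G$, and $V$ over the representations of $\wh M$.
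\end{cor}

\begin{rem}
Takaya \cite{Tak} treats $\mathrm{GL}_n$ and $\mathrm{GSp}_4$ using the known local Langlands correspondence. For tame groups with $p$ prime to the order of the Weyl group, Cotner and Feng \cite{CF} show that $\varphi_\pi$ is irreducible exactly when $\pi$ is non-singular, using Yu's construction. We know of no earlier published proof of Theorem \ref{thm:main} for an exceptional group.

Our proof uses no construction or classification of representations, with one exception. For ramified odd unitary groups with $p=2$, the argument of \S\ref{ssec:cong} does not apply. For these simple factors only, we rely on the endoscopic classification \cite{Mok} and its comparison with \cite{FS} in \cite{DvHKZ}.
\end{rem}

The proof rests on two facts that are special to the case $q\equiv1\bmod\ell$. In both, $G$ is simply connected and absolutely almost simple, and $\ell$ is large in terms of the root datum.

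The first fact is geometric (Theorem \ref{thm:generic}): a generic supercuspidal representation has a parameter which is irreducible even modulo $\ell$. We use a first Chern class on the Hecke stack, which generalizes Dat's Lefschetz operator \cite{Dat}. It acts by a scalar on the Whittaker sheaf, by a Casselman--Shalika computation in the style of \cite{FGV,NP}. Its commutator with a second Hecke operator is supported on the diagonal, as in the commutator relations of Liu and Wang \cite{LW} for algebraic curves. Together these force the parameter to have no deformations.

The second fact is a congruence (Proposition \ref{prop:cong}): the formal degree of a stable combination of non-generic supercuspidal representations is divisible by $\ell$. This comes from Springer theory on the parahoric Lie algebras.

For a given $F$ there may be no such $\ell$. We therefore pass to the unramified extension of large prime degree $n$ and take $\ell\mid q^n-1$. Representations are moved between the two fields modulo $n$, by the Tate cohomology of Treumann--Venkatesh \cite{TV} and Feng \cite{Fen}. The idea of changing primes in this way, using Scholze's independence of $\ell$ \cite{Sch}, also appears in \cite{CF}. We show that this base change exists for all supercuspidal representations and preserves stability.

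Section \ref{sec:Lef} proves the first fact. Section \ref{sec:stable} contains the congruence and the base change. The results above are deduced in \S\ref{sec:App}.

\subsection*{Notation}
\begin{itemize}
\item We fix a Borel subgroup $B=TN$ and a uniformizer $\varpi$. We write $Q$ for the Galois group of the splitting field of $G$, and $\wh{\mf g}=\Lie\wh G$. A parameter is irreducible if it factors through no proper parabolic of $\wh G\rtimes Q$.
\item A number is \emph{bounded} if it is at most a constant depending only on the root datum of $G$. It is \emph{large} if it exceeds a suitable such constant.
\item For each prime $\ell\neq p$ we fix $\Ql\cong\bb C$. Congruences are modulo the maximal ideal of $\ol{\bb Z}_\ell$. By \cite[Theorem 1.1]{Sch}, $\varphi_\pi$ is independent of $\ell$. It is compatible with reduction modulo $\ell$, parabolic induction, products, Weil restriction, and maps inducing isomorphisms of adjoint groups \cite[\S\S IX.5--IX.7]{FS}.
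\item We use the sheaf theory of \cite{HHS}. A representation of $G(F)$ is viewed as a sheaf on $\Bun_G$ by extension by zero along $i_1\colon[*/G(F)]\to\Bun_G$. For a generic character $\psi$ of $N(F)$ we put $\ca W_G=\cInd_{N(F)}^{G(F)}\psi$.
\item For any coefficients, a cuspidal sheaf is both $!$- and $*$-extended from the semistable locus, and its stalks have no proper Jacquet modules \cite[Theorem 1.3.2(1)]{HHS}.
\item We put $X=\mathrm{Div}^1$. It is proper and cohomologically smooth of dimension one, and the cohomology of a local system on $X$ is that of $W_F$.
\item Supercuspidal representations are understood to be irreducible.
\end{itemize}

\section{Lefschetz operators on the Whittaker sheaf}\label{sec:Lef}
In this section $G$ is simply connected and absolutely almost simple. Our goal is the following.

\begin{thm}\label{thm:generic}
Let $\ell$ be large, with $q\equiv1\bmod\ell$. If $\pi$ is a generic supercuspidal representation of $G(F)$, then $\varphi_\pi$ is irreducible modulo $\ell$. In particular $\varphi_\pi$ is irreducible.
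\end{thm}

\subsection{Preliminaries}\label{ssec:prelim}
For a facet $\f$ of the building, let $P_\f\subset G(F)$ be the parahoric subgroup. Let $\Lambda_\f\subset\Lie G$ be the Lie algebra of the parahoric group scheme of $G^{\ad}$. Let $H_\f$ be the reductive quotient of its special fiber, and $\Lambda_\f^+$ the kernel of $\Lambda_\f\to\Lie H_\f$.

For an integer $r\gg0$, the groups $K_\f=\exp(\varpi^r\Lambda_\f^+)\subset G(F)$ map isomorphically to the groups of \cite{SS} for $G^{\ad}$. Their idempotents $e_\f$ therefore form a consistent system in the sense of \cite{MS}. By \cite[Theorem 2.12]{MS}, the sum $\sum(-1)^{\dim\f}e_\f$ over a finite convex subcomplex is a projector onto the sum of the images of the $e_\f$.

We fix a closed alcove $\mathbf c$, give the pro-$p$ Iwahori subgroup volume $1$, and write $d(\pi)$ for the formal degree.

\begin{lem}\label{lem:degree}
Let $\pi$ be supercuspidal. For $r\gg0$ we have
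\begin{equation}\label{eq:degree}
d(\pi)=\sum_{\f\subset\mathbf c}(-1)^{\dim\f}\dim\pi^{K_\f}/\vol(P_\f).
\end{equation}
Suppose that $\ell$ is banal, or that $\ell$ is large and $q\equiv1\bmod\ell$. Then $d(\pi)$ is an $\ell$-adic unit. The reduction $\ol\pi$ is irreducible, projective and injective, and its Whittaker spaces have the same dimensions as those of $\pi$.
\end{lem}
\begin{proof}
Suppose that $h_\f\in\End(\pi^{K_\f})$ satisfy $\int_{P_\f}gh_\f g^{-1}dg=1$. Then
\[ \sum_{\f\subset\mathbf c}(-1)^{\dim\f}\int_{G(F)}g\,h_\f e_\f\,g^{-1}dg=\sum_{\text{all }\f}(-1)^{\dim\f}e_\f=\mathrm{id}_\pi, \]
the sums being finite on each vector by cuspidality. Schur orthogonality gives $d(\pi)=\sum(-1)^{\dim\f}\tr h_\f$. Scalar $h_\f$ give \eqref{eq:degree}.

Let $\pi_{\ca O}$ be an invariant admissible lattice over a finite extension $\ca O$ of $\bb Z_\ell$. We claim that $Y=\pi_{\ca O}^{K_\f}$ is projective over $\ca O[P_\f/K_\f]$. This is clear in the banal case. In the other case, the order formula for $H_\f(\bb F_q)$ shows that a Sylow $\ell$-subgroup of $P_\f$ lies in a maximal split torus. We show by induction that $Y$ is projective over each $\ell$-subgroup $A\neq1$ of that torus.

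Since $\ell$ is large, the roots trivial on $A$ span a proper subspace. So $A$ normalizes the unipotent radical $U$ of a proper parabolic with $U^A=1$. For a big $A$-stable compact open subgroup $U_0\subset U(F)$, cuspidality gives
\[ \sum_{u\in U_0/(U_0\cap K_\f)}e_\f\,u=0\quad\text{on }Y. \]
The only $A$-fixed coset is the trivial one. Thus $\mathrm{id}_Y$ is a sum of transfers from proper subgroups of $A$, and Higman's criterion proves the claim.

We can therefore choose the $h_\f$ integral, so $d(\pi)$ is integral. So is $d(\pi)^{-1}$, being the integral of a product of two integral matrix coefficients. The map $h\mapsto d(\pi)\tr(g^{-1}h)$ now identifies $\pi_{\ca O}\otimes\pi_{\ca O}^\vee$ with a direct factor of the Hecke algebra over $\ca O$. The assertions on $\ol\pi$ follow. For the last one, note that the $\psi$-coinvariants of $C_c^\infty(G(F),\ca O)$, hence of $\pi_{\ca O}$, are free over $\ca O$.
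\end{proof}

The next lemma is standard. It holds for all $G$ and all coefficients.

\begin{lem}\label{lem:CT}
Let $\ca S$ be a Satake sheaf, and let $\bigoplus_j\ca S_j$ be its hyperbolic restriction to the local Hecke stack of $M$, decomposed by degree. Then $\CT_P(T_{\ca S}A)$ has a finite filtration with graded pieces $T_{\ca S_j}(\CT_PA)$, natural in $\ca S$ and $A$. In particular, Hecke operators preserve cuspidal sheaves.
\end{lem}
\begin{proof}
Consider modifications $\ca E\dashrightarrow\ca E'$ with a $P$-structure on $\ca E'$. Stratify them by the relative degree of the induced $P$-structure on $\ca E$. A stratum classifies modifications $\ca E_P\dashrightarrow\ca E'_P$ of $P$-bundles. The map which remembers only $\ca E_P$ and $\ca E_M\dashrightarrow\ca E_M'$ is a base change of $[L^+P\backslash\Gr_P]\to[L^+P\backslash\Gr_M]$. The kernel of $L^+P\to L^+M$ is pro-unipotent, so the $!$-pushforward of $\ca S$ is the pullback of $\ca S_j$. Now apply base change and the projection formula.
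\end{proof}

\subsection{The Lefschetz operator}
For the rest of \S\ref{sec:Lef}, $\ell$ is large, $q\equiv1\bmod\ell$, and the coefficients are an algebraically closed field $k$ of characteristic $\ell$. We trivialize $\mu_\ell\subset F$ and omit Tate twists. The dualizing complex of $X$ is $k[2]$. A degree two endomorphism of a sheaf on a stack over $X$ is called \emph{scalar} if it is the cup product with a class in $H^2(X,k)$.

A line bundle on the Fargues--Fontaine curve can be restricted to a divisor $x\in X$, where it has a Chern class, the gerbe of its $\ell$-th roots. This defines $c_1\in H^2(\Bun_{\Gm}\times X,k)$. On a component $[*/F^\times]$ of $\Bun_{\Gm}$, the K\"unneth component
\begin{equation}\label{eq:Kummer}
c_1^{1,1}\in\Hom(F^\times,k)\otimes H^1(W_F,k)
\end{equation}
is, up to sign, the Kummer pairing $(a,w)\mapsto w(a^{1/\ell})/a^{1/\ell}$. So it is a non-degenerate tensor. The map $X\to[*/F^\times]$, $y\mapsto\ca O(y)$, is given by the reciprocity map \cite[\S II.2]{FS}. Hence $c_1(\ca O(y)|_x)\in H^2(X\times X,k)$ is non-zero.

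Let $\theta$ be the highest root of $G$ and $\lambda=\theta^\vee$. Let $V$ be the irreducible representation of $\wh G\rtimes Q$ of highest weight $\lambda$. It is self-dual, and its non-zero weights are the conjugates of $\lambda$. Its Satake sheaf $\ca S$ lives on $\Hck_\lambda\sqcup\Hck_0$, and is $k[d]$ on the open part $\Hck_\lambda$, where $d=\dim\Gr_\lambda$.

A modification of type $\lambda$ at $x$ reduces the fiber at $x$ to a parabolic which has $\theta$ as a character. This gives a class $c_1(\theta)\in H^2(\Hck_\lambda,k)$. As $\ell$ is large, there are no extensions between $V$ and the trivial representation. So the stalk of $\ca S$ along $\Hck_0$ lies in degrees $\le-2$, and the costalk in degrees $\ge2$. Therefore $c_1(\theta)$ extends uniquely to a map
\[ L\colon\ca S\to\ca S[2]. \]

\begin{prop}\label{prop:scalar}
Every map $L'\colon\ca S\to\ca S[2]$ acts on $T_V\ca W_G$ by a scalar.
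\end{prop}
\begin{proof}
The sheaf $\ca W_G$ is the $!$-pushforward of $\psi$ from $\Bun_N=[*/N(F)]$. So $T_V\ca W_G$ is the $!$-pushforward of $\ca S\otimes\psi$ from the stack of modifications $\ca E\dashrightarrow\ca E'$ at $x$ with an $N$-structure on $\ca E$. Stratify this stack by the weight $\nu$ of $V$ such that the induced $B$-structure $\ca E'_B$ has $T$-bundle $\ca O(\nu x)$.

We show that the strata with $\nu\neq-\lambda$ have zero pushforward to $\Bun_B\times X$. This suffices. Indeed, on the remaining stratum $L'$ is the cup product with a class pulled back from the quotient of a single $L^+N$-orbit by $L^+N$, and this quotient has the cohomology of $X$.

Fix a geometric point $(\ca E_B',x)$ and a uniformizer $\xi$ of $B_{\mathrm{dR}}^+$. The fiber $Z_\nu$ is the intersection of $\Gr_{\le\lambda}$ with a semi-infinite orbit. Each absolute simple root $\alpha$ gives a polar part map $f_\alpha\colon Z_\nu\to B_{\mathrm{dR}}/B_{\mathrm{dR}}^+$, defined up to translation. The pullback of $\psi$ is $\bigotimes f_\alpha^*\ca L_\alpha$. Here the character sheaf $\ca L_\alpha$ is obtained from a non-trivial character of the field of definition $F_\alpha$ of $\alpha$ through the fundamental exact sequence. On $\bb A^1=\xi^{-1}B_{\mathrm{dR}}^+/B_{\mathrm{dR}}^+$ it comes from the $F_\alpha$-torsor $\ca H^0(\ca O(1))\to\bb A^1$. The group $F_\alpha$ acts trivially on the cohomology of this perfectoid disc, so
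\[ R\Gamma_c(\bb A^1,\ca L_\alpha)=0. \]

If $\nu\neq0$, then $Z_\nu$ is a single orbit of a pro-unipotent group. The map $f=(f_\alpha)$ is an equivariant iterated affine space fibration onto
\[ \prod_{\langle\alpha,\nu\rangle>0}\xi^{-\langle\alpha,\nu\rangle}B_{\mathrm{dR}}^+/B_{\mathrm{dR}}^+ . \]
For $\nu\neq-\lambda$ this product has at least one factor, and the vanishing follows.

Let $\nu=0$. The space $\Gr_\lambda$ is an $\bb A^1$-bundle over a flag variety whose Schubert cells $C_\beta$ are indexed by the long roots. As in \cite{NP}, $Z_0$ is the union of the base point and the sets
\[ L^+N\cdot u_\beta(\xi^{-1}\Gm)\cong C_\beta\times\Gm,\qquad\beta>0\text{ long}. \]
On such a set $f$ vanishes unless $\beta$ is simple. If $\beta$ is simple, then $\dim C_\beta=d/2-1$, and $f$ is the projection to $\Gm$ inside the $\beta$-th coordinate axis. So $\ca K=f_!\ca S$ lives on the union of these axes and equals $k[2]$ away from the origin.

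Let $i$ be the inclusion of the origin and $j$ that of its complement. For a rank one local system $\ca L$ there is a triangle
\[ i^!\ca K\to R\Gamma_c(\ca K\otimes\ca L)\to\bigoplus_\beta R\Gamma_c(\bb A^1,j_*j^*\ca L)[2]. \]
For $\ca L=k$ the last term is zero, so $i^!\ca K=R\Gamma_c(Z_0,\ca S)$. This is the zero weight space of $V$. It lies in degree $0$ and has the components of dimension $d/2$ as a basis. In other words, $H^0(i^!j_!j^*\ca K)\to H^0(i^!\ca K)$ is bijective.

For $\ca L=\boxtimes\ca L_\alpha$ the last term is $\bigoplus_\beta k[1]$. Its boundary map factors through $H^0(i^!j_!j^*\ca K)=\bigoplus_\beta k$. It is onto this space, because $H^2_c(\Gm,\ca L_\beta)=0$. Hence the middle term vanishes.
\end{proof}

Let $\Delta\colon X\to X\times X$ be the diagonal. For a sheaf $A$ on a stack over $X\times X$ and $\omega\in\End(\Delta^*A)$, the Gysin map $\Delta_*k\to k[2]$ gives
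\[ \gys(\omega)\colon A\to\Delta_*\Delta^*A\xrightarrow{\ \omega\ }\Delta_*\Delta^*A=A\otimes\Delta_*k\to A[2]. \]
For a representation $V'$ of $\wh G\rtimes Q$, the Satake sheaf of $V\boxtimes V'$ over $X\times X$ is both $\ca S\star\ca S_{V'}$ and $\ca S_{V'}\star\ca S$.

\begin{prop}\label{prop:comm}
We have $L\star1-1\star L=\gys(\omega)$ for some $\omega\in\End_{\wh G\rtimes Q}(V\otimes V')$. If $V'=V$, then the map
\[ \omega_*\colon\End V\to\End V,\qquad a\mapsto(\tr\otimes\mathrm{id})((a\otimes1)\omega) \]
has a non-zero projection to the direct summand $\wh{\mf g}$ of $\End V$.
\end{prop}
\begin{proof}
The two maps agree off the diagonal. The sheaf is universally locally acyclic over $X\times X$, so its $\Delta^!$ is its $\Delta^*[-2]$. This gives $\omega$.

Let $V'=V=\bigoplus V_j$, graded by the value $j$ of $\theta$ on weights. Thus $V_2$ is the highest weight line. Pull back to the Grassmannian over $X\times X$, apply hyperbolic restriction to $\Gr_T$, and push forward along $\theta$ to $\Gr_{\Gm}$. The sheaf becomes the direct sum of the local systems $V_i\boxtimes V_j$, placed on the graphs of $(x,y)\mapsto ix+jy$.

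In either order of convolution, the type of the modification at $x$ filters this sum according to $i$, compatibly with $L$. So the diagonal block of $L$ on $V_2\boxtimes V_j$ can be computed on the corresponding stratum. There it is the Chern class of $\theta(\ca E_T)|_x$, where $\ca E_T$ is the $T$-bundle just before the modification at $x$. The line bundle $\theta(\ca E_T)$ is trivial in one order and is $\ca O(\pm jy)$ in the other. Taking traces gives
\[ \tr(\omega\mid V_2\otimes V_j)\,\gys(1)=\pm j\dim V_j\cdot c_1(\ca O(y)|_x), \]
where the left side involves the diagonal block of $\omega$, and the sign is independent of $j$. Multiply by $j$ and sum. The integer $\sum j^2\dim V_j$ is positive and bounded, so the result is non-zero. Thus $\omega_*$ of the projector to $V_2$ has non-zero trace pairing with $\theta\in\Lie\wh T$.
\end{proof}

\subsection{Vanishing of constant terms}
Let $\pi$ now denote the reduction to $k$ of a generic supercuspidal representation. By Lemma \ref{lem:degree} it is a direct summand of a Whittaker sheaf. So every map $\ca S\to\ca S[2]$ acts on $T_V\pi$ by a scalar.

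\begin{prop}\label{prop:cusp}
The sheaf $\pi$ is cuspidal.
\end{prop}
\begin{proof}
By transitivity it suffices to treat a maximal parabolic $P$. Let $\chi$ generate the group of $F$-rational characters of $M$, and grade $\Bun_M$ by $\deg\chi(\ca E_M)$. The trivial bundle is semistable, so the degrees occurring in $\CT_P\pi$ are bounded on one side. Suppose that $\CT_P\pi\neq0$, and let $A$ be its part in the extreme degree.

By Lemma \ref{lem:CT}, the corresponding extreme part of $\CT_P(T_V\pi)$ is $T_{V_e}A$ up to a shift. Here $V_e$ is the minuscule representation of $\wh M$ whose weights are the conjugates of $\lambda$, or of $-\lambda$, under the Weyl group of $M$. The relevant stratum is a single $L^+P$-orbit in $\Gr_\lambda$. So $L$ acts on $T_{V_e}A$ by the class $\pm c_1(\theta)$ on the Hecke stack of $M$, and this action is scalar.

Write $m\theta=a\chi+\theta'$, with $m,a$ non-zero bounded integers and $\theta'$ in the root lattice of $M$. A degree two endomorphism of $T_{V_e}A$ has a partial trace
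\[ A\boxtimes k_X\to T_{V_e^\vee}T_{V_e}A\to T_{V_e^\vee}T_{V_e}A[2]\to A\boxtimes k_X[2]. \]
The partial trace of $c_1(\chi)$ is $\pm\dim V_e\cdot c_1(\chi(\ca E_M)|_x)$. That of $c_1(\theta')$ is pulled back from $H^2([X/L^+M^{\ad}],k)$, which is $H^2(X,k)$ since $M^{\ad}$ is semisimple. Hence $c_1(\chi(\ca E_M)|_x)$ acts on $A\boxtimes k_X$ by a scalar. By \eqref{eq:Kummer}, the class $\val\circ\chi\in H^1(\Bun_M,k)$ acts on $A$ by zero.

Let $Y$ be a non-zero cohomology group of a stalk of $A$. It is a representation of some $M_b(F)$, and its self-extension defined by $\val\circ\chi$ splits. So there is $\nabla\in\End_kY$ with
\begin{equation}\label{eq:nabla}
\nabla g-g\nabla=\val\chi(g)\cdot g\qquad(g\in M_b(F)).
\end{equation}

Let $\nu$ be the sum of the weights of $V_e$, a central cocharacter of $M$, and put $z=\nu(\varpi)$. Then $\val\chi(z)\neq0$ in $k$. We claim that $z$ satisfies a non-zero polynomial of bounded degree on $Y$.

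Let $w\in W_F$ lift $\varpi$. By Cayley--Hamilton and the spectral action, $w$ is killed on $T_V\pi$ by the characteristic polynomial of $\varphi_\pi(w)$ on $V$. The same then holds on $T_{V_e}A$. Put $h=\dim V_e$. On $T_{V_e}^hA$ the diagonal action of $w$ is a product of $h$ commuting operators killed by this polynomial, so it satisfies a polynomial of bounded degree. The direct summand $T_{\det V_e}A$ is the translate of $A$ by $\ca O(\pm\nu x)$. On it $w$ acts through $z^{\pm1}$, up to a constant, by reciprocity. This proves the claim.

By \eqref{eq:nabla}, the derivative of the minimal polynomial of $z$ also kills $Y$. This is absurd, as its degree is positive and less than $\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:generic}}
Let $Z=\operatorname{Spec}R$ be the component of the scheme of parameters over $k$ which carries $\pi$. The spectral action \cite[Theorem X.0.1]{FS} gives an exact functor $\ca M(K)=R\Hom(\pi,K*\pi)$ on $\Perf(Z/\wh G)$. Let $\ca A$ be the derived endomorphism algebra of $\pi$ after extension of scalars from $\Perf(Z/\wh G)$ to $\Perf(Z)$. It is an $R$-algebra, and
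\[ \ca A\otimes_RK=\varinjlim_U\ca M(K\otimes U), \]
where $U$ runs over the finite-dimensional $\wh G\rtimes Q$-stable subspaces of $\ca O(\wh G)$.

\medskip\noindent\emph{Step 1: a point of the support.} We show that $\ca A\neq0$. Otherwise some embedding $k\subset U$ induces the zero map $\pi\to T_U\pi$. By the main lemma of \cite{Hab}, there is an equivariant map $U\to\End(\mathrm{St})$ sending $1$ to $1$, for a suitable Steinberg module $\mathrm{St}$ of $\wh G$. Then $T_{\mathrm{St}}\pi=0$.

Both $\mathrm{St}$ and $\pi$ lift to $\ca O$. Hecke operators preserve universally locally acyclic sheaves \cite[Theorem IX.2.2]{FS}, so the endomorphism complex of the lift of $T_{\mathrm{St}}\pi$ is perfect over $\ca O$. By Nakayama's lemma it vanishes. This is impossible, since in characteristic zero the trivial representation is a summand of $\End(\mathrm{St})$.

As $R$ is noetherian, some derived fiber of $\ca A$ is a non-zero algebra. After enlarging $k$, we get $\rho\in Z(k)$ and an $R$-linear map $\ca A\to k_\rho$ sending $1$ to $1$. It gives a natural transformation
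\[ \mu\colon\ca M(K)\to K_\rho \]
to the fiber at $\rho$. Invariant functions act on $\pi$ by scalars, so the semisimplification of $\rho$ is $\varphi_\pi$.

\medskip\noindent\emph{Step 2: a splitting.} Let $I\subset R$ be the ideal of the reduced orbit closure of $\rho$. A finite-dimensional subrepresentation $U\subset I$ gives a map $T_U\pi\to\pi$. By Proposition \ref{prop:cusp} and Lemma \ref{lem:CT}, $T_U\pi$ is cuspidal, so it is a complex of representations of $G(F)$. If the map were non-zero, it would have a section, because $\pi$ is simple, projective and injective. Applying $\mu$, the evaluation $U\to k$ at $\rho$ would be non-zero, which is false. Therefore $I$ maps to zero in $H^0(\ca A)$.

The formation of $\Hom_{W_F}(V_\rho,V\otimes R/I)$ commutes with pullback along the flat orbit map $\wh G\to\operatorname{Spec}R/I$. So this module has an element whose value at $\rho$ is the identity. We map it to $H^0(\ca A)\otimes V$ and pass to a finite stage of the colimit. We obtain $U$ such that
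\begin{equation}\label{eq:split}
\ca M(V\otimes U)\xrightarrow{\ \mu\ }V_\rho\otimes U\xrightarrow{\ \mathrm{ev}_1\ }V_\rho
\end{equation}
has a $W_F$-equivariant section on $H^0$. Here $W_F$ acts through the factor $V$.

\medskip\noindent\emph{Step 3: deformations.} Consider the complex of local systems
\[ \ca M(V\boxtimes V^\vee\boxtimes V\boxtimes U) \]
on $X^4$, with coordinates $(x,x',y,y')$. Let $L$ act on the Hecke operator at $x$. If that operator is applied to $\pi$ first, the action is scalar. If it is applied last, adjunction moves it to the other copy of $\pi$ and replaces $L$ by another map $\ca S\to\ca S[2]$. So the action is again scalar. By Proposition \ref{prop:comm}, the sum of three Gysin terms, along $x=x'$, $x=y$ and $x=y'$, is the cup product with a class pulled back from the factor $x$.

These terms are defined by maps of representations, so they commute with $\mu$. Restrict to $x'=x$, and fix $y'$ at a geometric point. Precompose with $k\to V\otimes V^\vee$ and postcompose with $\mu$ and $\mathrm{ev}_1$. We get a relation in
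\[ \Hom_{X\times X}\bigl(k\boxtimes\ca M(V\otimes U),\ \End V_\rho\boxtimes V_\rho[2]\bigr). \]
On the target, the terms for $x'$ and $y'$ and the scalar term are pulled back from the first factor. So they have K\"unneth type $(2,0)$, and the component of type $(1,1)$ of the remaining term vanishes.

That term is \eqref{eq:split} followed by $\gys(\omega)\in H^2(X\times X,\End V_\rho\boxtimes\End V_\rho)$. By Poincar\'e duality on $X$, the component of $\gys(\omega)$ of type $(1,1)$ corresponds, up to sign, to the endomorphism $\omega_*$ of $H^1(W_F,\End V_\rho)$. Hence \eqref{eq:split} lifts to every self-extension of $V_\rho$ whose class is in the image of $\omega_*$. By Step 2, all these extensions split.

Thus $\omega_*$ is zero on $H^1$. As $\ell$ is large, $\End V$ is a semisimple representation of $\wh G\rtimes Q$ and $\wh{\mf g}$ is simple. Proposition \ref{prop:comm} now gives $H^1(W_F,\wh{\mf g}_\rho)=0$. The Euler characteristic is zero, so also $H^0(W_F,\wh{\mf g}_\rho)=0$.

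\medskip\noindent\emph{Step 4: conclusion.} Suppose that the semisimplification of $\rho$ is reducible. Then $\wh{\mf g}_\rho$ has a trivial subquotient. So does its subspace of invariants under the prime-to-$\ell$ inertia group. On this subspace a generator $\tau$ of the $\ell$-part of tame inertia is unipotent, so $\tau^\ell=1$ and $\tau^q=\tau$. Thus $\tau$ commutes with Frobenius. They have $(1,1)$ as a joint eigenvalue, so they fix a non-zero vector. This contradicts Step 3.\qed

\section{Structure of stable supercuspidal characters}\label{sec:stable}
\subsection{Stable averages}
In this subsection $G$ is any quasi-split group. The operator $\st$ is an orthogonal projector for the elliptic inner product. The use of Hecke operators to produce stable characters is due to Fu \cite{Fu}. We need the following exact form.

\begin{lem}\label{lem:st}
There are a bounded integer $D>0$ and a virtual representation $\mathbf V$ of $\wh G/Z(\wh G)$ such that, for all irreducible $\pi$, the character of $i_1^*T_{\mathbf V}i_{1*}\pi$ on the elliptic set is $D\st\Theta_\pi$. Moreover, $\st$ commutes with pullback to $G^{\mathrm{sc}}(F)$.
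\end{lem}
\begin{proof}
Let $\gamma$ be strongly regular elliptic, with centralizer $T_\gamma$. There are surjective homomorphisms
\[ X_*(T_\gamma^{\mathrm{sc}})\to H^1(F,T_\gamma^{\mathrm{sc}})\to\ker\bigl(H^1(F,T_\gamma)\to H^1(F,G)\bigr). \]
So each $\nu$ in the coroot lattice gives a stable conjugate $\gamma_\nu$ of $\gamma$. The middle group is killed by the order $m$ of the automorphism group of the root system. Hence $\st\Theta(\gamma)$ is the average of $\Theta(\gamma_\nu)$ over any set $\Xi$ of representatives of the coroot lattice modulo $m$. This proves the last assertion.

By \cite[Proposition 6.4.5, Theorem 6.5.2]{HKW}, for a representation $V$ of $\wh G/Z(\wh G)$ the character of $i_1^*T_Vi_{1*}\pi$ at $\gamma$ is $\sum_\nu\dim V[\nu]\,\Theta_\pi(\gamma_\nu)$, up to replacing $V$ by its dual. Take for $\mathbf V$ the virtual representation with character $\sum_w\sum_{\nu\in\Xi}e^{w\nu}$, where $w$ runs over the absolute Weyl group.
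\end{proof}

In particular $D\langle\st\Theta_\pi,\Theta_{\pi'}\rangle$ is an integer for supercuspidal $\pi,\pi'$. If it is non-zero, then $\varphi_\pi=\varphi_{\pi'}$, since excursion operators commute with Hecke operators.

In the local character expansion \cite{HC} of a supercuspidal $\pi$, the constant term is a fixed non-zero multiple of $d(\pi)$. The other terms are homogeneous of non-zero degree. So $\st$ preserves the constant term. Thus $\st\Theta_\pi\neq0$, and for supercuspidal $\pi_i$,
\begin{equation}\label{eq:const}
\st\Theta_\pi=\sum a_i\Theta_{\pi_i}\quad\Longrightarrow\quad d(\pi)=\sum a_id(\pi_i).
\end{equation}

\subsection{A congruence for formal degrees}\label{ssec:cong}
For the rest of \S\ref{sec:stable}, $G$ is simply connected and absolutely almost simple. If $p=2$, we assume that it is not a ramified odd special unitary group. Then every relative root of $G^{\ad}$ over $\breve F$ has non-zero differential modulo $p$.

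\begin{prop}\label{prop:cong}
Let $\ell$ be large, with $q\equiv1\bmod\ell$. Let $\Theta=\sum a_i\Theta_{\pi_i}$ be stable on the elliptic set, where $a_i\in\ol{\bb Z}_\ell$ and the $\pi_i$ are supercuspidal. If no $\pi_i$ is generic, then $\sum a_id(\pi_i)\equiv0$.
\end{prop}

We first need two identities from Springer theory \cite{Spr}. We include a proof, since the characteristic may be bad.

Let $H$ be a connected reductive group over $\bb F_q$, with Frobenius $\sigma$ and a rational Borel pair. Write $\mf h\supset\mf b=\mf t\oplus\mf n$ for the Lie algebras, $W$ for the Weyl group, $a=\dim\mf t$ and $b=\dim\mf n$. Let $T_w$ be the maximal torus of type $w$. We write $|H|$ and $|T_w|$ for the numbers of rational points. Assume that each $\Lie T_w$ has a rational element $\gamma_w$ on which no root vanishes.

Let $\ca N=H\cdot\mf b^\perp\subset\mf h^*$. Call $\xi\in\mf b^\perp$, and its conjugates, \emph{regular} if $\xi$ is non-zero on each simple root space. By the Bruhat decomposition, this means that $\xi$ kills the Lie algebra of only one Borel subgroup. Fix a non-trivial character $\psi_0$ of $\bb F_q$.

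\begin{lem}\label{lem:Springer}
Let $u=\sum_{\xi\in\ca N(\bb F_q)}m(\xi)\,\psi_0\circ\xi$ be an invariant function on $\mf h(\bb F_q)$. Then $u(\gamma_w)$ depends only on the $\sigma$-conjugacy class of $w$, and
\begin{equation}\label{eq:A}
\frac{q^bu(0)}{|H|}=\frac1{|W|}\sum_w\frac{\sgn(w)\,u(\gamma_w)}{|T_w|}.
\end{equation}
If $H$ is semisimple and $m$ vanishes on regular elements, then
\begin{equation}\label{eq:B}
\sum_w\sgn(w)\,u(\gamma_w)=0.
\end{equation}
\end{lem}
\begin{proof}
The Grothendieck map $\tilde{\mf h}\to\mf h$ is small, and is a $W$-torsor over the dense set of conjugates of elements of $\mf t$ on which no root vanishes. So the pushforward $\ca K$ of the constant sheaf to $\mf h\times\mf t$ is $W$-equivariant. Its further pushforward $\ca G$ to $\mf h$ is a shifted semisimple perverse sheaf with endomorphism algebra the group algebra of $W$.

For $\gamma\in\mf t^{w\sigma}$, let $k_{w,\gamma}$ be the trace of $w\sigma$ on $\ca K|_{\mf h\times\gamma}$. Put $g_w=\sum_\gamma k_{w,\gamma}$. If $\gamma$ corresponds to $\gamma_w$, then $k_{w,\gamma}(Y)$ counts the $h\in H(\bb F_q)/T_w(\bb F_q)$ with $\mathrm{Ad}(h)\gamma_w=Y$.

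The Fourier transform of $\ca K$ along $\mf h$ is the pushforward of the Artin--Schreier sheaf of $\langle\xi|_{\mf t},\gamma\rangle$ from $\tilde{\mf h}^*\times\mf t$. Here $\tilde{\mf h}^*$ is the bundle over the flag variety with fiber $\mf n^\perp$. If $\xi\in\ca N\cap\mf n^\perp$, then $\xi|_{\mf t}$ lies in $\ca N$ and has a closed orbit, so it is zero. Hence over $\ca N\times\mf t$ this transform is the pullback of the Springer sheaf $\mathrm{Spr}$ on $\ca N$, which is also the transform of $\ca G$. Define $Q_w$ as $\sgn(w)$ times the trace of $w\sigma$ on $\mathrm{Spr}$. For the unnormalized Fourier transforms we get
\[ \wh k_{w,\gamma}|_{\ca N}=q^b\sgn(w)Q_w,\qquad\wh g_w=q^{a+b}\sgn(w)Q_w . \]
The first formula gives
\begin{equation}\label{eq:pair}
u(\gamma_w)\,|H|/|T_w|=q^b\sgn(w)\sum_\xi m(\xi)Q_w(\xi),
\end{equation}
which proves the first assertion. Taking $u=g_{w'}$ gives
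\begin{equation}\label{eq:orth}
\sum_\xi Q_w(\xi)\ol{Q_{w'}(\xi)}=\#\{v\in W\mid vw\sigma(v)^{-1}=w'\}\cdot|H|/|T_w| .
\end{equation}

The map $\tilde{\mf h}^*\to\mf h^*$ is proper, between smooth varieties of the same dimension. It is surjective, since the bundle with fiber $\mf n^*$ has non-zero top Chern class. So the constant sheaf is a summand of its pushforward. Restricting, the constant sheaf on $\ca N$ is a summand of $\mathrm{Spr}$. It is indecomposable, hence simple up to shift, and it is the only summand which is non-zero at regular points. So it is the isotypic part for a character of $W$.

For a simple reflection $s$, the transform of $\ca G^s$ is supported on $H\cdot\mf p_s^\perp$, where $\mf p_s$ is the corresponding minimal parabolic subalgebra. This contains no regular element. So the character is $\sgn$. Thus $|W|^{-1}\sum Q_w=1$ on $\ca N$, and $Q_w=1$ on regular elements. Now \eqref{eq:pair} gives \eqref{eq:A}.

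Let $H$ be semisimple, and put $v=|W|^{-1}\sum|T_w|Q_w$. The average of $|T_w|$ is $q^a$. So $v=q^a$ on the regular elements, of which there are $|H|q^{-a}$. By \eqref{eq:orth}, $\sum_\xi|v(\xi)|^2=q^a|H|$. Hence $v$ vanishes on all other elements, and \eqref{eq:pair} gives \eqref{eq:B}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cong}]
A combination of discrete series characters which is stable on the elliptic set is stable \cite[Theorem 6.1]{Art}. Take $r$ so big that the local character expansions of the $\pi_i$ hold on all $\varpi^r\Lambda_\f$. Let $u_\f$ be the character of $\Lambda_\f/\Lambda_\f^+=\Lie H_\f$ on $\sum a_i\pi_i^{K_\f}$. Its value at $\gamma$ is the average of $\Theta\circ\exp$ over $\varpi^r(\gamma+\Lambda_\f^+)$. It is $H_\f(\bb F_q)$-invariant by stability.

If $\xi$ occurs in $u_\f$, then it is the reduction of a multiple $Y$ of an element of a nilpotent coadjoint orbit occurring in the expansion of some $\pi_i$. The form $Y$ kills a Borel subalgebra. By the Iwasawa decomposition, this Borel contains a maximal split torus whose apartment contains $\f$. So $\xi\in\ca N$, and Lemma \ref{lem:Springer} applies to $u_\f$. The elements $\gamma_w$ exist because $q>\ell$ is large.

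Let $\f_0\subset\mathbf c$ be the special vertex given by a pinning. The simple roots of $H_{\f_0}$ are the simple relative roots of $G$ over $\breve F$. So if $\f=\f_0$ and $\xi$ is regular, then $Y$ is regular nilpotent. This makes some $\pi_i$ generic \cite{MW,Var}. Hence \eqref{eq:B} holds for $u_{\f_0}$.

Let $\breve S\subset T^{\ad}$ be the maximal $\breve F$-split torus, and $W$ its Weyl group. The Weyl group $W_\f$ of $H_\f$ is a subgroup of $W$, with equality for $\f_0$. We claim that, for $w\in W_\f$, the number $\Phi(w)=u_\f(\gamma_w)$ does not depend on $\f$.

Choose an integral element $\gamma\in\Lie\breve S$ over $\breve F$, fixed by $w\sigma$, on which all roots take unit values. By Lang's theorem there is $g$ in the parahoric of $\f$ over $\breve F$ such that $g^{-1}\sigma(g)$ represents $w$. Then $\mathrm{Ad}(g)\gamma$ lifts $\gamma_w$. Let $\mf t^+$ be the positive part of the Moy--Prasad filtration of $\Lie T$ over $\breve F$. Since the root values are units, successive approximation shows that $\mathrm{Ad}(g)\gamma+\Lambda_\f^+$ is swept out, with constant Jacobian, by the conjugates of $\mathrm{Ad}(g)(\gamma+(\mf t^+)^{w\sigma})$ under the pro-unipotent radical of the adjoint parahoric. So $u_\f(\gamma_w)$ is the average of $\Theta(\exp\varpi^r\mathrm{Ad}(g)(\gamma+Y))$ over $Y\in(\mf t^+)^{w\sigma}$. For different $\f$ these elements are stably conjugate, which proves the claim.

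We have $\vol(P_\f)=|H_\f|q^{-b}$, with $b$ as in Lemma \ref{lem:Springer}, and $|T_w|=\det(q-w\sigma)$, where $\sigma$ acts on $X_*(\breve S)$ with finite order. So \eqref{eq:degree} and \eqref{eq:A} give
\begin{align*}
\sum a_id(\pi_i)&=\sum_{\f\subset\mathbf c}\frac{(-1)^{\dim\f}}{|W_\f|}\sum_{w\in W_\f}\frac{\sgn(w)\Phi(w)}{\det(q-w\sigma)}\\
&=\frac1{|W|}\sum_{w\in W}\sgn(w)\Phi(w)\frac{\det(1-w\sigma)}{\det(q-w\sigma)}.
\end{align*}
The second equality is the Lefschetz formula for $w\sigma$ on the compact torus obtained by dividing the apartment of $\breve S$ by the translations in the affine Weyl group.

If $\det(1-w\sigma)\neq0$, the last fraction is congruent to $1$. If $\det(1-w\sigma)=0$, then $T_w$ contains a non-trivial split torus. So the $p$-element $\exp(\varpi^r\gamma_w)$ of $P_{\f_0}/K_{\f_0}$ commutes with an element of order $\ell$. The lattices in $\pi_i^{K_{\f_0}}$ are projective by the proof of Lemma \ref{lem:degree}, so $\Phi(w)\equiv0$. Therefore
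\[ \sum a_id(\pi_i)\equiv\frac1{|W|}\sum_{w\in W}\sgn(w)\Phi(w), \]
which is zero by \eqref{eq:B}.
\end{proof}

\subsection{Unramified base change}
Let $n$ be a prime, $E/F$ the unramified extension of degree $n$, and $C=\langle\sigma\rangle$ its Galois group. We take $n$ sufficiently big in terms of $G$, $F$ and the finitely many representations under discussion. Since $q^n\equiv q\bmod n$, the prime $n$ is then banal for both $G(F)$ and $G(E)$. These groups have the same standard parabolics.

In this subsection $k=\ol{\bb F}_n$, congruences are modulo $n$, and $\wh H^*$ is Tate cohomology of $C$. We let $K$ be one of the groups $K_{\f_0}$ for $G(E)$, and $K_F=K^\sigma$. Restriction of functions gives a surjective algebra homomorphism
\[ \Br\colon\ca H_k(G(E),K)^C\to\ca H_k(G(F),K_F), \]
whose kernel is the set of norms. An invariant $h$ acts on $\wh H^*(Y^K)=\wh H^*(Y)^{K_F}$ through $\Br(h)$ \cite[\S\S4, 6]{TV}.

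\begin{prop}\label{prop:BC}
Let $\pi$ be a supercuspidal representation of $G(F)$. There are a $\sigma$-invariant supercuspidal representation $\Pi$ of $G(E)$ and a sign $\epsilon$ with the following properties.
\begin{enumerate}
\item We have $\wh H^0(\ol\Pi)\cong\ol\pi$. For all small $K$, the map $\Br$ sends the central idempotent of $\ol\Pi$ to that of $\ol\pi$, and $\tr(h\mid\ol\Pi)=\epsilon\tr(\Br(h)\mid\ol\pi)$.
\item If $\Pi$ is generic for a $\sigma$-invariant character of $N(E)$, then $\pi$ is generic for its restriction to $N(F)$.
\item If $\varphi_\Pi$ is irreducible, then so is $\varphi_\pi$.
\end{enumerate}
\end{prop}
\begin{proof}
Call a smooth $k$-representation $Y$ of $G(E)\rtimes C$ \emph{null} if $\ol\pi$ does not occur in $\wh H^*(Y)$. Null representations are stable under sums and summands, and satisfy two-out-of-three in short exact sequences. Those induced from $G(E)$ are null. So are those induced from proper standard parabolics, since Tate cohomology commutes with such induction \cite[\S3]{TV}. On the other hand, $\cInd_K^{G(E)}k$ is not null for small $K$.

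We claim that a representation with no cuspidal subquotient is null. Let $M$ be a proper standard Levi, and $\tau$ an irreducible cuspidal $k$-representation of the group $M(E)^0$ generated by the compact subgroups. In banal characteristic $\tau$ is projective and lifts uniquely to characteristic zero \cite[\S4]{DHKM2}. By uniqueness, the central idempotent of the lift is defined over the Witt ring $W(k)$. So $\tau$ lifts to a projective $W(k)$-lattice $\tilde\tau$.

Let $\ca P_\tau$ be the normalized parabolic induction of $\cInd_{M(E)^0}^{M(E)}\tilde\tau$. It is finitely generated and projective, by second adjointness \cite{DHKM1}. The reductions of the $\ca P_\tau$ generate the non-cuspidal part of the category. By the geometric lemma, $\Hom(\ca P_\tau,\ca P_{\tau'})$ has a finite filtration whose graded pieces are direct sums of the modules
\[ \Hom_{M(E)^0}(\tilde\tau,mw\tilde\tau'), \]
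which are free of rank at most one. Here $m\in M(E)/M(E)^0$, and $w$ is a Weyl element carrying $M'$ to $M$. Both have representatives in $G(F)$. So the category splits into blocks, each involving a bounded number of pairs $(M,\tau)$.

It suffices to treat a $\sigma$-stable block. Then $\sigma$ fixes each of its pairs. Choose intertwiners $\sigma_\tau$ on the $\tilde\tau$ such that the scalars $\sigma_\tau^n$ are congruent to $1$. The induced operator on $\Hom(\ca P_\tau,\ca P_{\tau'})$ has scalar $n$-th power and preserves the above filtration and lines. Since $W(k)$ has no non-trivial $n$-th root of unity, it is a scalar. This scalar is congruent to $1$.

So modulo $n$ all maps between the $\ca P_\tau$ are equivariant. Hence every object of the block has a functorial equivariant structure $\sigma_0$. With this structure it is null, because it has a finite projective resolution \cite{Vig}. Any other equivariant structure is $\sigma_0v$ for an automorphism $v$ with $v^n=1$. Filtering by the powers of the nilpotent map $v-1$ proves the claim.

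Consequently some $\sigma$-invariant irreducible cuspidal $\ol\Pi$ is not null. Let $\Pi$ be its lift \cite[Proposition 4.15]{DHKM2}.

The algebra $\End(\ol\Pi^K)$ is a direct factor of the Hecke algebra, so it is a permutation $k[C]$-module. By the tensor product rule for Jordan blocks, $\ol\Pi^K$ is the sum of a free module and copies of a single block $J$, of size $1$ or $n-1$. So $\wh H^0(\End\ol\Pi^K)$ is the matrix algebra $\End\wh H^0(\ol\Pi^K)$. It is a direct factor of $\ca H_k(G(F),K_F)$, and must be the factor of $\ol\pi$. The trace on $\ol\Pi^K$ kills norms, so it is a multiple of the trace of this matrix algebra. The multiple is $\epsilon\equiv\dim J$, which does not change as $K$ shrinks. This proves (1).

Twisted coinvariants under $N(E)$ are a filtered colimit of images of idempotents of $\sigma$-stable pro-$p$ groups. So they commute with $\wh H^0$. In (2) the Whittaker space of $\ol\Pi$ is a line, which has non-zero Tate cohomology. Thus (2) follows from Lemma \ref{lem:degree}.

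For (3), Feng's theorem \cite[Theorem 1.3.1, Example 1.4.2]{Fen} says that the parameter of the Frobenius twist of $\ol\Pi$ is the semisimplification of $\varphi_{\ol\pi}|_{W_E}$. So it suffices to show that $\varphi_\Pi$ stays irreducible modulo $n$. Its image $\Gamma$ is finite and $\wh{\mf g}^\Gamma=0$. It is therefore enough that $n\nmid|\Gamma|$.

By Jordan's theorem, a Sylow $n$-subgroup $A$ of $\Gamma$ is abelian, normal, and centralized by a subgroup of bounded index. Frobenius acts on the intersection of $A$ with inertia by the power $q^n$, whose order modulo $n$ tends to infinity with $n$. So this intersection is trivial, and $A$ is central. Suppose that $s\in A$ has order $n$. Then $s$ lies in the connected center $Z_s$ of its connected centralizer in $\wh G$. The group $\Gamma$ acts on $X_*(Z_s)$ through a group of order prime to $n$, and fixes a non-zero vector modulo $n$. So it fixes a non-zero cocharacter, contradicting $\wh{\mf g}^\Gamma=0$.
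\end{proof}

\begin{prop}\label{prop:ascent}
Let $\pi,\pi'$ be supercuspidal, with base changes $(\Pi,\epsilon)$ and $(\Pi',\epsilon')$. Then
\[ \langle\st\Theta_\Pi,\Theta_{\Pi'}\rangle=\epsilon\epsilon'\langle\st\Theta_\pi,\Theta_{\pi'}\rangle . \]
\end{prop}
\begin{proof}
Both sides lie in $D^{-1}\bb Z\cap[-1,1]$ by Lemma \ref{lem:st}. So it suffices to prove a congruence.

Fix $K_F$ with $\pi'^{K_F}\neq0$ before choosing $n$, and give $K_F$ and $K$ volume one. Let $f_{\pi'}$ be the central idempotent of $\pi'$ at level $K_F$, divided by $\dim\pi'^{K_F}$. It is a matrix coefficient whose elliptic orbital integrals are $\Theta_{\pi'}(\gamma^{-1})$. Let $\delta$ be the Weyl discriminant, and put
\[ Z_F(t)=\int_{G(F)_{\mathrm{ell}}}\st\Theta_\pi(\gamma)\,f_{\pi'}(\gamma)\,t^{\val\delta(\gamma)}\,d\gamma . \]
This power series converges absolutely at $t=1$ to $\langle\st\Theta_\pi,\Theta_{\pi'}\rangle$. Define $Z_E(t)$ in the same way.

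We first compare coefficients. Proposition \ref{prop:BC}(1) gives $f_{\Pi'}\equiv\epsilon'f_{\pi'}$ on $G(F)$, and $\Theta_\Pi\equiv\epsilon\Theta_\pi$ on its regular elements. The splitting field of a maximal $F$-torus $T'$ has degree prime to $n$. So $T'$ is elliptic over $F$ exactly when it is elliptic over $E$, and $H^1(F,T')=H^1(E,T')$. Hence $\st\Theta_\Pi\equiv\epsilon\st\Theta_\pi$ on $G(F)_{\mathrm{ell}}$. Each coefficient of $Z_E$ is a finite sum of an $n$-integral $\sigma$-invariant function over cosets of a small $\sigma$-stable pro-$p$ group. The free orbits contribute zero modulo $n$, and the fixed cosets are those of $G(F)$. Thus $Z_E\equiv\epsilon\epsilon'Z_F$ coefficientwise.

Next we find a product $\Psi(u,t)$ of factors $1-u^at^b$ with $a,b\ge1$, depending only on the root datum, such that $\Psi(q^{-1},t)Z_F(t)$ is a polynomial. By the Weyl integration formula, $Z_F$ is a finite combination of integrals of $\phi(\gamma)t^{\val\delta(\gamma)}$ over compact tori $T'(F)$. Here
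\[ \phi(\gamma)=|\delta(\gamma)|\,\Theta_\pi(\iota\gamma)\,\Theta_{\pi'}(\gamma^{-1}), \]
and $\iota$ is an embedding stably conjugate to the inclusion.

Let $s\in T'(F)$ have a centralizer with $b$ roots. If $b=0$, the integrand is constant near $s$. Otherwise write $\Lie T'=\mf z\oplus\mf t'$, according to the center and the derived algebra of the centralizer. By Harish-Chandra's expansion around $s$ and $\iota s$ \cite{HC}, for small $Y\in\mf z$ and $Y'\in\mf t'$,
\[ \phi(s\exp(Y+Y'))=\sum_{a=0}^{2b}\phi_a(Y'),\qquad\phi_a(\varpi^2Y')=q^{-a}\phi_a(Y'). \]
Choose small lattices $\Lambda\subset\mf z$ and $\Lambda'\subset\mf t'$. Let $I_j$ be the integral over $Y\in\Lambda$ and $Y'\in\varpi^{2j}\Lambda'\setminus\varpi^{2j+2}\Lambda'$. Then $(I_j)$ is a sum of geometric progressions with ratios $c_a=q^{-a-2\dim\mf t'}t^{2b}$. So $\prod_a(1-c_a)\sum_jI_j$ is a finite combination of the $I_j$ with polynomial coefficients. Each $I_j$ is an integral over a compact open set whose points have smaller centralizers. Induction on $b$ and compactness give $\Psi$.

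The same $\Psi$ works for $E$. The polynomials $\Psi(q^{-n},t)Z_E(t)$ and $\epsilon\epsilon'\Psi(q^{-1},t)Z_F(t)$ are congruent. Put $t=1$. We have $\Psi(q^{-n},1)\equiv\Psi(q^{-1},1)$, and this is a unit for big $n$.
\end{proof}

\subsection{Stable packets of supercuspidal representations}
\begin{thm}\label{thm:core}
Let $G$ be as in \S\ref{ssec:cong}, and let $\pi$ be supercuspidal. Suppose that $\st\Theta_\pi=\sum a_i\Theta_{\pi_i}$, with $\pi_i$ distinct supercuspidal representations and $a_i\neq0$. Then $\varphi_\pi$ is irreducible, and for each Whittaker datum some $\pi_i$ is generic.
\end{thm}
\begin{proof}
The $a_i$ lie in $D^{-1}\bb Z$. Since $\st$ is an orthogonal projector, $\langle\st\Theta_\pi,\Theta_\pi\rangle=\sum a_i^2\neq0$. So we may assume that $\pi=\pi_1$, and then $a_1=\sum a_i^2$.

Take $n$ big, with base changes $(\Pi_i,\epsilon_i)$. The $\Pi_i$ are distinct. By Proposition \ref{prop:ascent}, the coefficient of $\Theta_{\Pi_i}$ in $\st\Theta_{\Pi_1}$ is $\epsilon_1\epsilon_ia_i$, and the squared norm of $\st\Theta_{\Pi_1}$ is $a_1=\sum a_i^2$. Hence
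\[ \st\Theta_{\Pi_1}=\sum\epsilon_1\epsilon_ia_i\,\Theta_{\Pi_i}. \]

Let $\ell$ be a prime factor of $(q^n-1)/(q-1)$. As $n\nmid q-1$, the order of $q$ modulo $\ell$ is $n$. So $\ell>n$ is large, and the residue cardinality of $E$ is $1$ modulo $\ell$. By \eqref{eq:const} and Lemma \ref{lem:degree},
\[ \sum\epsilon_1\epsilon_ia_i\,d(\Pi_i)=d(\Pi_1) \]
is an $\ell$-adic unit. By Proposition \ref{prop:cong}, some $\Pi_i$ is generic.

The set of the $\Pi_i$ is stable under $G^{\ad}(E)$. So we may choose $\Pi_i$ generic for any given $\sigma$-invariant generic character of $N(E)$. Every generic character of $N(F)$ is the restriction of such a character. Theorem \ref{thm:generic} shows that $\varphi_{\Pi_i}$ is irreducible. By Proposition \ref{prop:BC} and independence of $\ell$, the representation $\pi_i$ is generic and $\varphi_{\pi_i}$ is irreducible. Finally $\varphi_{\pi_i}=\varphi_\pi$ by Lemma \ref{lem:st}.
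\end{proof}

\section{Applications}\label{sec:App}
We return to an arbitrary quasi-split group and to $\Ql$-coefficients.

\subsection{Supercuspidal $L$-packets}\label{ssec:packets}
\begin{proof}[Proof of Theorem \ref{thm:packets}]
The implication (1)$\Rightarrow$(2) is the known inclusion recalled in the introduction; it follows from \cite[Theorem 2]{Tak}. The implication (1)$\Rightarrow$(3) follows from compatibility with parabolic induction.

Under (2) or (3), all constituents of $i_1^*T_Vi_{1*}\pi$ are supercuspidal. Under (2) this follows from $i_{1*}\pi=i_{1!}\pi$ and Lemma \ref{lem:CT}. Under (3) it holds because they have parameter $\varphi_\pi$. So (4) holds by Lemma \ref{lem:st}.

Assume (4). The constituents of $\pi|_{G^{\mathrm{sc}}(F)}$ are conjugate under $G(F)$, so they have the same stable average. By Lemma \ref{lem:st} they satisfy (4). Irreducibility of $\varphi_\pi$ depends only on its image in the $L$-group of $G^{\mathrm{sc}}$, and genericity can be tested on $G^{\mathrm{sc}}(F)$. So we may assume that $G$ is simply connected. Stable averages are non-zero and compatible with products and Weil restriction. So we may also assume that $G$ is absolutely almost simple. Theorem \ref{thm:core} now gives (1) and the last assertion, unless $p=2$ and $G=\mathrm{SU}_m$ is ramified with $m$ odd.

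In that case choose a supercuspidal representation $\tilde\pi$ of $\mathrm U_m(F)$ containing $\pi$. By \cite{Mok}, it lies in a packet of discrete series attached to a discrete parameter $\varphi$, and the packet has a generic member for each Whittaker datum. The endoscopic character identities show that $\st\Theta_{\tilde\pi}$ is the average of the characters of the members. Its restriction to $\mathrm{SU}_m(F)$ is a positive combination of discrete series characters. So (4) forces all members to be supercuspidal. By M\oe glin's description of the supercuspidal members \cite{Moe}, $\varphi$ is trivial on $\mathrm{SL}_2$, hence irreducible. It equals $\varphi_{\tilde\pi}$ by \cite[Theorem II]{DvHKZ}.
\end{proof}

\subsection{Cuspidal sheaves}\label{ssec:main}
Let $\ca R$ be the pullback to $\Bun_G$ of the sheaf on $\Bun_{G^{\mathrm{ab}}}$ given on each component by the group algebra of the lattice $G^{\mathrm{ab}}(F)/G^{\mathrm{ab}}(F)^0$. Tensoring with $\ca R$ preserves cuspidal sheaves, by the projection formula. It commutes with Hecke operators at a geometric point of $X$, since these only translate the components of $\Bun_{G^{\mathrm{ab}}}$; compare \cite[\S4.2]{HI}.

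\begin{lem}\label{lem:block}
Let $A$ be cuspidal, and suppose that $i_1^*A$ has a non-zero component in the Bernstein block of a supercuspidal representation $\pi$. Then $\pi$ lies in the localizing subcategory generated by $A\otimes\ca R$. In particular, $\pi$ is a cuspidal sheaf.
\end{lem}
\begin{proof}
The sheaf $i_{1!}i_1^*A$ is a direct summand of $A$. Its tensor product with $\ca R$ is a sum of copies of $\cInd_{G(F)^0}^{G(F)}i_1^*A$. An irreducible constituent $\pi_0$ of $\pi|_{G(F)^0}$ is projective and injective, so a shift of it is a summand of $i_1^*A|_{G(F)^0}$. Finally, $\cInd\pi_0$ is a projective generator of the block.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $A\neq0$ be cuspidal and supported on reducible parameters. Each $T_V$ with $V\neq0$ preserves these properties, since $A$ is a summand of $T_{V^\vee}T_VA$. After applying a suitable $T_V$, we may assume that $A$ is non-zero on the neutral component of $\Bun_G$. Then $i_1^*A$ has a non-zero component in the block of some supercuspidal $\pi$.

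The idempotent of the reducible locus is constant on this block, so $\varphi_\pi$ is reducible. But $\pi$ is a cuspidal sheaf by Lemma \ref{lem:block}. This contradicts Theorem \ref{thm:packets}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gen}]
Let $A\neq0$ be cuspidal. After a Hecke translation, choose $\pi$ as in Lemma \ref{lem:block}. By Theorem \ref{thm:packets} and Lemma \ref{lem:st}, some $i_1^*T_V\pi$ has a supercuspidal constituent $\pi'$ which is a quotient of $\ca W_G$. By Lemma \ref{lem:block}, $T_V(A)\otimes\ca R$ has a non-zero component in the block of $\pi'$, and hence so does $T_VA$. The component of $\ca W_G$ in this block is projective and non-zero, so it is a generator. Thus $R\Hom(\ca W_G,T_VA)\neq0$.

Now let $A\neq0$ be arbitrary. By second adjointness \cite[Theorem 1.2.1]{HHS}, the right adjoint of $\Eis_P$ is the constant term for the opposite parabolic, up to an invertible twist. Choose a minimal standard $P$ for which this right adjoint does not kill $A$. Its value on $A$ is a non-zero cuspidal sheaf on $\Bun_M$. The first part, applied to $M$, gives $R\Hom(\Eis_P(T_V\ca W_M),A)\neq0$ for some $V$.
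\end{proof}

\end{document}
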